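# The growth of Betti and Bass numbers over local rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a finitely generated module of infinite projective dimension over a commutative noetherian local ring $R$. We prove that its Betti numbers lie between two positive multiples of $n^{d-1}\gamma^n$, for an integer $d\ge1$ and a real number $\gamma\ge1$. Only finitely many pairs $(\gamma,d)$ occur over $R$. In particular, intermediate growth is impossible, which solves a problem of Avramov. We prove that the Bass numbers of every non-Gorenstein local ring grow exponentially, answering a question of Huneke, Jorgensen and Leuschke. Finally, we construct a module whose Betti numbers are periodic and not constant. Thus Betti sequences need not be eventually non-decreasing, which answers questions of Avramov and Ramras.

## 1. Introduction

Let $(R,\mathfrak m,k)$ be a commutative noetherian local ring and $M$ a finitely generated $R$-module. Put
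$$\beta_n(M)=\dim_k\operatorname{Tor}^R_n(M,k),\qquad P_M(t)=\sum_n\beta_n(M)t^n,\qquad \mu^n(R)=\dim_k\operatorname{Ext}^n_R(k,R).$$
The *curvature* of $M$ is $\operatorname{curv}M=\limsup\beta_n(M)^{1/n}$. It is finite [Av, 4.1.5]. We consider four questions.

1. If $\beta_n(M)$ is not bounded by a polynomial, is $\operatorname{curv}M>1$? [Av, Problem 4.3.7]
2. Does $\lim\beta_n(M)^{1/n}$ exist? Do only finitely many curvatures occur over $R$? (See [Av, §4.3] and [Pu].)
3. If $R$ is not Gorenstein, do the numbers $\mu^n(R)$ grow exponentially? This question originates with Huneke; see [JL] and [CSV].
4. Is $\beta_n(M)$ eventually non-decreasing [Av, Problem 4.3.3]? Must it either be eventually constant or tend to infinity [Ra]?

**Previous results.** For $M=k$, Question 1 was settled by Gulliksen and Avramov; see [Av, §8]. For general modules, positive answers required extra hypotheses. Examples are finite complete intersection dimension [AGP], Golod and generalized Golod rings [Pe, Su], $\mathfrak m^3=0$ [Le], and small multiplicity [GP]. The recent paper [Pu] takes the existence of the limit in Question 2 as a hypothesis even for $M=k$, and records the finiteness question as open.

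Question 3 was answered for Golod rings, fiber products, Teter rings and rings with $\mathfrak m^3=0$ [JL, CSV], and in embedding codepth at most 3 [Av2], among other classes. Kimura [Ki] recently answered it for positively graded Cohen–Macaulay domains, Cohen–Macaulay monomial quotients, and graded rings with non-symmetric Hilbert series. In general it was not known whether the Bass numbers of a non-Gorenstein ring are unbounded.

Kimura also proved the following result over arbitrary local rings. We use it in Section 5.

> **Kimura's theorem** [Ki, Theorem 2.1]. If $\operatorname{pd}_RM=\infty$, then the ratios $\beta_{n+1}(M)/\beta_n(M)$ are bounded.

**New results.** We answer all four questions. Theorems A and B hold over every commutative noetherian local ring.

**Theorem A.** *Suppose that $\operatorname{pd}_RM=\infty$, and put $\gamma=\operatorname{curv}M$. There are an integer $d=d(M)\ge1$ and constants $c,C>0$ such that*
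$$c\,n^{d-1}\gamma^n\le\beta_n(M)\le C\,n^{d-1}\gamma^n\qquad\text{for all }n\ge1 .$$
*The function $(1-\gamma t)^dP_M(t)$ has a finite positive limit as $t\uparrow1/\gamma$.*

*Moreover, there is an integer $r$, depending only on $R$, such that*
$$d(M_1)+\dots+d(M_s)\le r-1$$
*whenever $M_1,\dots,M_s$ have infinite projective dimension and distinct curvatures. If $R$ is artinian, any $r$ with $\mathfrak m^r=0$ works.*

So Questions 1 and 2 have positive answers, and every unbounded Betti sequence tends to infinity.

**Theorem B.** *If $R$ is not Gorenstein, there are a real number $\gamma>1$, an integer $d\ge1$ and constants $c,C>0$ such that*
$$c\,n^{d-1}\gamma^n\le\mu^n(R)\le C\,n^{d-1}\gamma^n\qquad\text{for all }n\gg0 .$$
*In particular, the Betti numbers of a canonical module of a non-Gorenstein Cohen–Macaulay local ring grow exponentially.*

**Theorem C.** *For every field $k$ there are a finite-dimensional commutative local $k$-algebra $R$ and a finitely generated $R$-module whose minimal free resolution is periodic of period 4, with Betti numbers*
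$$69988,\ 69980,\ 69980,\ 69988,\ \ 69988,\ 69980,\ 69980,\ 69988,\ \dots$$

So both parts of Question 4 have negative answers. The example also shows that the bounds in Theorem A cannot be improved to an asymptotic equality, and that $\beta_{n+1}(M)/\beta_n(M)$ need not converge. We do not address the separate question in [JL] about the first two Betti numbers of a canonical module.

**Method.** In the graded case, Kimura uses the zeros of the Hilbert series $H_R$ and the substitution $t\mapsto1/t$. Following this idea, we attach to any local ring a function $h(t)$ that plays the role of $|H_R(-t)|$. It measures how close to exact a finite minimal free complex can be. Our main tool, Theorem 3.1, says that $h$ obeys an inequality of the same shape as Lagrange interpolation for a polynomial of degree less than $r$.

The formal properties of $h$ resemble those of the rank functions in [CL]. The use of Loewy length to force a composite to vanish is in the spirit of [ABIM]. Theorem C is proved independently in Section 6.

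## 2. The function $h$

Complexes are graded homologically, with $X[1]_n=X_{n-1}$. In Sections 2–5, tensor products are over $R$ and $t$ is a positive real number.

A *minimal complex* is a complex $G$ of finitely generated free modules with $\partial G\subseteq\mathfrak mG$. Put $P_G(t)=\sum_n(\operatorname{rank}G_n)t^n$. A *test complex* is a nonzero bounded minimal complex. The tensor product of two test complexes is a test complex.

For a complex $X$ whose homology modules have finite length, define
$$|X|(t)=\sum_n\ell(H_nX)\,t^n,\qquad h_X(t)=\inf_G\frac{|X\otimes G|(t)}{P_G(t)},$$
where $G$ runs over all test complexes. These take values in $[0,\infty]$ and depend only on the isomorphism class of $X$ in the derived category. Clearly $h_X\le|X|$ and $h_{X[1]}=t\,h_X$. By minimality, $h_X=|X|$ if $X$ is a complex of $k$-vector spaces with zero differential.

Filtering $G$ by its brutal truncations gives
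$$|X\otimes G|\le|X|\,P_G .\tag{1}$$
This also holds when $X$ is bounded and $G$ is only bounded below. By (1), the ratio defining $h_X(t)$ does not increase when $G$ is tensored with another test complex. Hence **a single test complex approximates finitely many values $h_X(t)$ at once**, even for different $X$ and $t$.

**Lemma 2.1.**

(a) *For an exact triangle $X'\to X\to X''\to$, one has $h_X\le h_{X''}+h_{X'}$ and $h_{X''}\le h_X+t\,h_{X'}$.*

(b) *If $X$ is bounded and $F$ is a bounded below minimal complex with $P_F(t)<\infty$, then $h_{X\otimes F}(t)=P_F(t)h_X(t)$.*

*Proof.* (a) Use the long exact homology sequence and simultaneous approximation. The second inequality follows by rotating the triangle.

(b) If $F$ is a test complex, "$\le$" follows from (1). The inequality "$\ge$" holds because $F\otimes G$ is a test complex whenever $G$ is. In general, apply (a) to
$$X\otimes F_{<n}\to X\otimes F\to X\otimes F_{\ge n}\to,$$
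and note that $|X\otimes F_{\ge n}|(t)\to0$ by (1). ∎

Let $K$ be the Koszul complex on minimal generators $x_1,\dots,x_e$ of $\mathfrak m$, and put $h=h_K$. Applying (b) to the minimal resolution of $M$ gives
$$P_M(t)\,h(t)=h_{K\otimes M}(t)\qquad\text{whenever }P_M(t)<\infty .\tag{2}$$
For $M=k$ the right side is $(1+t)^e$. Thus
$$h(t)>0\quad\text{for all sufficiently small }t.\tag{3}$$

We recall a construction of Serre. For $r\gg0$, the subcomplex $K'\subseteq K$ with $K'_i=\mathfrak m^{r-i}K_i$ is exact. Indeed, by the Artin–Rees lemma, each cycle in $K'_i$ is a sum $\sum x_jz_j$ with cycles $z_j\in\mathfrak m^{r-i-1}K_i$. This sum is the boundary of $\sum\epsilon_j\wedge z_j\in K'_{i+1}$, where $\partial\epsilon_j=x_j$.

Fix such an $r$ and put $Y=K/K'$. If $R$ is artinian, we may instead take $Y=K$ and any $r$ with $\mathfrak m^r=0$. In either case $Y\simeq K$, and $Y$ belongs to the class
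$$\mathcal C=\{\text{complexes of finitely generated }R/\mathfrak m^r\text{-modules concentrated in degrees }0,\dots,e\}.$$
For $X\in\mathcal C$ put $\|X\|=\sum_i\ell(X_i)$.

For a minimal complex $G$ and $n\in\mathbb Z$, put
$$A(n)=G_{\ge n}[-n],\qquad B(n)=G_{<n}[1-n].$$
These complexes lie in degrees $\ge0$ and $\le0$, respectively. The differential $G_n\to G_{n-1}$ defines a chain map $f_n\colon A(n)\to B(n)$ with entries in $\mathfrak m$. Up to sign, it fits into an exact triangle
$$G[-n]\to A(n)\xrightarrow{f_n}B(n)\to .\tag{4}$$

For $u>0$ define
$$\kappa_u(t)=\begin{cases}(u-t)/u&\text{if }t\le u,\\ (t-u)/(ut)&\text{if }t\ge u.\end{cases}$$
When $t$ and $u$ stay in a compact subset of $(0,\infty)$, this lies between two positive multiples of $|t-u|$. For a test complex $G$, summing geometric series gives
$$\sum_{n\in\mathbb Z}u^nP_{A(n)}(t)=\frac{P_G(u)}{\kappa_u(t)}\quad(t<u),\qquad
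\sum_{n\in\mathbb Z}u^nP_{B(n)}(t)=\frac{P_G(u)}{\kappa_u(t)}\quad(t>u).\tag{5}$$

## 3. The interpolation inequality

**Theorem 3.1.** *Let $X\in\mathcal C$ and $0<t_1<\dots<t_r$. If $t<t_1$ or $t>t_r$, then*
$$h_X(t)\le\sum_{j=1}^r\max\{1,(t/t_j)^e\}\;h_X(t_j)\prod_{i\ne j}\frac{\kappa_{t_i}(t)}{\kappa_{t_i}(t_j)} .$$

*Proof.* Fix a test complex $G$. Put $\eta_j=|X\otimes G|(t_j)/P_G(t_j)$ and $\Pi=\prod_iP_G(t_i)$. For $\mathbf n\in\mathbb Z^r$ and $0\le j\le r$, let
$$W^j_{\mathbf n}=X\otimes\bigotimes_{i\le j}B(n_i)\otimes\bigotimes_{i>j}A(n_i).$$
The map $f_{n_j}$ induces a chain map $W^{j-1}_{\mathbf n}\to W^j_{\mathbf n}$. By (4) there is an exact triangle $Z^j_{\mathbf n}\to W^{j-1}_{\mathbf n}\to W^j_{\mathbf n}\to$, where
$$Z^j_{\mathbf n}=X\otimes G[-n_j]\otimes\bigotimes_{i<j}B(n_i)\otimes\bigotimes_{i>j}A(n_i).$$
The composite $W^0_{\mathbf n}\to W^r_{\mathbf n}$ is $X\otimes f_{n_1}\otimes\dots\otimes f_{n_r}$. **It is zero**, because $\mathfrak m^rX=0$.

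The kernel of a composite has length at most the sum of the lengths of the kernels, and the same holds for cokernels. So for every $q$,
$$\ell(H_qW^0_{\mathbf n})\le\sum_j\ell(H_qZ^j_{\mathbf n}),\qquad
\ell(H_qW^r_{\mathbf n})\le\sum_j\ell(H_{q-1}Z^j_{\mathbf n}).\tag{6}$$

We sum over $\mathbf n$ with weights $\mathbf t^{\mathbf n}=\prod_it_i^{n_i}$. All terms are nonnegative, so the order of summation does not matter. The complex $Z^j_{\mathbf n}$ depends on $n_j$ only through a shift. Hence (1) gives
$$\sum_{n_j}t_j^{n_j}\ell(H_qZ^j_{\mathbf n})\le t_j^{-q}\,|X\otimes G|(t_j)\prod_{i<j}P_{B(n_i)}(t_j)\prod_{i>j}P_{A(n_i)}(t_j).$$
Since $t_1<\dots<t_r$, formula (5) applies to each remaining index. We obtain
$$\sum_{\mathbf n}\mathbf t^{\mathbf n}\,\ell(H_qZ^j_{\mathbf n})\le t_j^{-q}\,\frac{\eta_j\Pi}{\prod_{i\ne j}\kappa_{t_i}(t_j)} .\tag{7}$$

Suppose that $t<t_1$. The definition of $h_X$ gives $h_X(t)\prod_iP_{A(n_i)}(t)\le|W^0_{\mathbf n}|(t)$, and $W^0_{\mathbf n}$ lies in degrees $q\ge0$. By (5), (6) and (7),
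$$\frac{h_X(t)\,\Pi}{\prod_i\kappa_{t_i}(t)}\le\sum_j\frac{\eta_j\Pi}{\prod_{i\ne j}\kappa_{t_i}(t_j)}\ \sum_{q\ge0}t^qt_j^{-q}.$$
The last sum equals $1/\kappa_{t_j}(t)$.

If $t>t_r$, use $W^r_{\mathbf n}$ instead. It lies in degrees $q\le e$. We get the same inequality with the last sum replaced by
$$\sum_{q\le e}t^qt_j^{1-q}=\frac{(t/t_j)^e}{\kappa_{t_j}(t)}.$$

In both cases this is the desired inequality with $\eta_j$ in place of $h_X(t_j)$. Simultaneous approximation finishes the proof. ∎

**Corollary 3.2.** *The function $h$ has at most $r-1$ zeros. If $u_1,\dots,u_s>0$ are distinct and $h(t)=O(|t-u_i|^{D_i})$ as $t\to u_i$, with integers $D_i\ge1$, then $\sum D_i\le r-1$.*

*Proof.* If $h$ had $r$ zeros, Theorem 3.1 applied to $Y$ would contradict (3).

If the second assertion fails, we may lower the $D_i$ and discard some points so that $\sum D_i=r$. Use the $r$ nodes $u_i-a\delta$, where $1\le a\le D_i$, and fix $t<\min u_i$. As $\delta\to0$, a node near $u_i$ contributes $O(\delta^{D_i}/\delta^{D_i-1})$ to the bound for $h(t)$. Hence $h(t)=0$, again contradicting (3). ∎

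**Remark.** Question 1 can already be answered. Let $\rho<\infty$ be the radius of convergence of $P_M$. Apply Theorem 3.1 with nodes $\rho-r\delta,\dots,\rho-\delta$ and a fixed small $t$. By (3), the value of $h$ at some node is at least a fixed positive multiple of $\delta^{r-1}$. The right side of (2) is bounded near $\rho$, so $P_M(\rho-r\delta)=O(\delta^{1-r})$. If $\rho=1$, taking $\delta=1/n$ gives $\beta_n(M)=O(n^{r-1})$.

**Proposition 3.3.** *If $I_R(t)=\sum_n\mu^n(R)t^n$ converges for $0<t<1$, then $R$ is Gorenstein.*

*Proof.* Completion preserves Bass numbers, so assume that $R$ is complete. Let $(-)^\vee$ denote Matlis duality, and let $\Delta$ be a normalized dualizing complex. We use two standard facts [CFH, Chapter 18]:

- The minimal free resolution $F$ of $\Delta$ has $\operatorname{rank}F_n=\mu^n(R)$.
- By local duality, $\mathbf R\!\operatorname{Hom}(X,\Delta)\simeq X^\vee$ if $H(X)$ has finite length.

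Since $K\cong\operatorname{Hom}(K,R)[e]$, we get $K\otimes F\simeq K^\vee[e]$.

The operation $G\mapsto G^*=\operatorname{Hom}(G,R)$ permutes the test complexes, and $(K\otimes G)^\vee\cong K^\vee\otimes G^*$. Hence $h_{K^\vee}(t)=h(1/t)$. Lemma 2.1(b) now gives
$$I_R(t)\,h(t)=t^e\,h(1/t)\qquad(0<t<1).\tag{8}$$

For $0<\delta<1/(2r)$, take the nodes $1-r\delta,\dots,1-\delta$. Let $s$ be a node at which $h$ is largest. By Corollary 3.2, $h(s)>0$. The nodes are at least $\delta$ apart, and $1/s$ is within $3r\delta$ of each of them. So Theorem 3.1 gives $h(1/s)\le C\,h(s)$, with $C$ independent of $\delta$.

By (8), $I_R(s)\le C$. Letting $\delta\to0$ gives $\sum_n\mu^n(R)\le C$. Thus $\mu^n(R)=0$ for $n\gg0$, and $R$ is Gorenstein. ∎

## 4. Dividing by a zero

Fix $u>0$. Put $J=[u/2,2u]$ and $\kappa=\kappa_u$. In this section $C$ denotes constants that depend only on $e,r,u$ and may change from line to line.

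**Lemma 4.1.** *For $X\in\mathcal C$ and $s,t\in J$, one has $h_X(t)\le C\|X\|$ and $|h_X(s)-h_X(t)|\le C\|X\|\,|s-t|$.*

*Proof.* The first assertion follows from $h_X\le|X|$. For the second, let $G$ be a test complex with ranks $b_p$, and put $\theta=t/s$.

Suppose that $\theta<1$. The complexes $X\otimes G_{\le j}$ and $X\otimes G$ have the same homology in degrees $<j$. In degrees $\ge j$, the first involves only the $G_p$ with $j-e\le p\le j$. Therefore
$$h_X(s)P_{G_{\le j}}(s)\le\sum_{n\le j}\ell(H_n(X\otimes G))s^n+C\|X\|\sum_{p=j-e}^jb_ps^p .$$
Multiply by $(1-\theta)\theta^j$ and sum over $j\in\mathbb Z$. This yields
$$h_X(s)P_G(t)\le|X\otimes G|(t)+C\|X\|\,|1-\theta|\,P_G(t).$$

If $\theta>1$, use $G_{\ge j}$ with weights $(1-\theta^{-1})\theta^j$. The homology is now unchanged in degrees $>j+e$, and the remaining degrees involve only $j\le p\le j+e$. The same inequality results.

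Divide by $P_G(t)$ and take the infimum over $G$. Then interchange $s$ and $t$. ∎

For $N\ge0$, let $\mathcal H(N)$ be the closure, in the uniform norm on $J$, of the set of finite sums
$$\sum\lambda_ah_{X_a}\qquad\text{with}\quad X_a\in\mathcal C,\quad\lambda_a\ge0,\quad\sum\lambda_a\|X_a\|\le N.$$
By Lemma 4.1 and the Arzelà–Ascoli theorem, $\mathcal H(N)$ is a compact set of continuous functions with values in $[0,CN]$. Its members satisfy the inequality of Theorem 3.1 at points of $J$.

**Lemma 4.2.** *For each $\varphi\in\mathcal H(N)$ there is $\varphi^\flat\in\mathcal H(CN)$ such that*
$$|\varphi(t)-\kappa(t)\varphi^\flat(t)|\le C\varphi(u)\qquad\text{for all }t\in J.$$

*Proof.* By linearity and compactness, it suffices to treat $\varphi=h_X$ and $N=\|X\|$, with the weaker bound $C(h_X(u)+\varepsilon)$ for arbitrary $\varepsilon>0$.

Choose a test complex $G$, with ranks $b_p$, such that
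$$|X\otimes G|(u)\le(h_X(u)+\varepsilon)P_G(u).$$
Let $X(n)=\tau_{\le e}(X\otimes A(n))$ be the soft truncation. This is the quotient complex obtained by discarding the degrees above $e$ and factoring out the boundaries in degree $e$. Then $X(n)\in\mathcal C$ and $\|X(n)\|\le\|X\|(b_n+\dots+b_{n+e})$. Hence the finite sum
$$\varphi^\flat=\frac1{P_G(u)}\sum_nu^nh_{X(n)}$$
belongs to $\mathcal H(C\|X\|)$.

The complex $X\otimes B(n)$ vanishes above degree $e$, so $X\otimes f_n$ factors as
$$X\otimes A(n)\to X(n)\to X\otimes B(n).$$
By (4), the fiber of the composite is $X\otimes G[-n]$. The fiber of the first map has homology only in degrees $q>e$. The fiber of the second has homology only in degrees $q\le e$. The octahedral axiom shows that, in these respective ranges, the homology is $H_{n+q}(X\otimes G)$. Write $\eta_p=\ell(H_p(X\otimes G))$. By Lemma 2.1,
$$|h_{X(n)}(t)-P_{A(n)}(t)h_X(t)|\le C\sum_{q>e}\eta_{n+q}t^q,$$
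$$|h_{X(n)}(t)-P_{B(n)}(t)h_X(t)|\le C\sum_{q\le e}\eta_{n+q}t^q .$$

Use the first inequality for $t<u$ and the second for $t>u$. Multiply by $u^n/P_G(u)$, sum over $n\in\mathbb Z$, and apply (5). This gives
$$\Bigl|\varphi^\flat(t)-\frac{h_X(t)}{\kappa(t)}\Bigr|\le C(h_X(u)+\varepsilon)\sum_q(t/u)^q,$$
where the sum is over $q>e$ if $t<u$, and over $q\le e$ if $t>u$. In both cases the sum is at most $C/\kappa(t)$. At $t=u$ the assertion is trivial. ∎

If $\varphi(u)=0$, the lemma says that $\varphi=\kappa\varphi^\flat$. Repeating this shows that finite orders of vanishing are integers.

**Corollary 4.3.** *Let $\varphi\in\mathcal H(N)$. Either $\varphi=O(\kappa^j)$ for every $j$, or $\varphi=\kappa^D\psi$ for an integer $D\ge0$ and a continuous function $\psi$ on $J$ with $\psi(u)>0$.* ∎

We also need a uniform version. For $0<\delta\le1/2$, let $[\varphi]_\delta$ be the maximum of $\varphi$ on $[u(1-\delta),u]$.

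**Lemma 4.4.** *For each $j\ge0$ there is a constant $C_j$, depending only on $j,e,r,u$, such that*
$$\varphi(t)\le C_j\Bigl([\varphi]_\delta\sum_{i=0}^{j-1}\bigl(\kappa(t)/\delta\bigr)^i+N\kappa(t)^j\Bigr)$$
*for all $\varphi\in\mathcal H(N)$, $t\in J$ and $0<\delta\le1/2$.*

*Proof.* On $[u(1-\delta),u(1-\delta/2)]$ we have $\kappa\ge\delta/2$, so Lemma 4.2 gives $\varphi^\flat\le C[\varphi]_\delta/\delta$ there. Apply Theorem 3.1 to $\varphi^\flat$ with the nodes $t_i=u(1-\delta+i\delta/(2r))$, $1\le i\le r$. For $t_r<t\le u$, all its coefficients are bounded independently of $\delta$. Hence
$$[\varphi^\flat]_\delta\le C[\varphi]_\delta/\delta.$$

The case $j=0$ of the lemma is the bound $\varphi\le CN$. For the induction step, apply the case $j-1$ to $\varphi^\flat$ in the inequality $\varphi\le C[\varphi]_\delta+\kappa\varphi^\flat$. ∎

## 5. Proofs of Theorems A and B

Let $F$ be the minimal free resolution of $M$, where $\operatorname{pd}M=\infty$. Put
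$$u=1/\gamma\in(0,1],\qquad a_n=\beta_n(M)u^n>0.$$
We use the notation of Section 4 for this $u$. Constants may now depend on $R$ and $M$, but not on $n$, $t$, $\delta$ or the parameter $L$ introduced below.

Form $A(n)$ and $B(n)$ from $F$. For $n\ge0$ put $\varphi_n=u^nh_{K\otimes A(n)}$. Since $A(n)$ resolves the $n$th syzygy of $M$, the homology of $K\otimes A(n)$ lies in degrees $0,\dots,e$. So this complex is quasi-isomorphic to $\tau_{\le e}(Y\otimes A(n))\in\mathcal C$, whose norm is at most $\|Y\|\sum_{i=0}^e\beta_{n+i}(M)$. By Kimura's theorem,
$$\varphi_n\in\mathcal H(Ca_n).\tag{9}$$

For $t<u$, Lemma 2.1(b) gives
$$\varphi_n(t)=h(t)\sum_{i\ge0}a_{n+i}(t/u)^i\le(u/t)^n\varphi_0(t).\tag{10}$$
For every $t$, Lemma 2.1 applied to the triangle (4), tensored with $K$, gives
$$t\,h(t)\sum_{i=1}^na_{n-i}(u/t)^i\le\varphi_n(t)+t\,(u/t)^n\varphi_0(t).\tag{11}$$

**Step 1: the order of the singularity.** By Corollaries 3.2 and 4.3, $h$ vanishes at $u$ to a finite integer order $D\ge0$. For $t<u$ we have $\varphi_0=P_Mh\ge h$. So $\varphi_0$ vanishes to order $D-d$, for an integer $d$ with $0\le d\le D$. Consequently there is $\alpha>0$ with
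$$P_M(t)\sim\alpha\,(1-t/u)^{-d}\qquad(t\uparrow u).\tag{12}$$
By (10) and continuity, we also have
$$[\varphi_n]_\delta\le C(1-\delta)^{-n}\delta^{D-d}.\tag{13}$$

Suppose that $d=0$. Apply Lemma 4.4 to $\varphi_n$ with $j=D$, and let $\delta\to0$ with $n$ and $t$ fixed. By (9) and (13), we obtain $\varphi_n\le Ca_n\kappa^D$. Divide by $h$ and let $t\uparrow u$ in (10). This gives
$$\sum_{i\ge n}a_i\le Ca_n\qquad\text{for all }n.$$
The tails $T_n=\sum_{i\ge n}a_i$ therefore satisfy $T_{n+1}\le(1-1/C)T_n$. So $a_n$ decays exponentially, contradicting $\limsup a_n^{1/n}=1$. Hence $d\ge1$.

Since $d\le D$, and $D$ depends only on $R$ and $\gamma$, Corollary 3.2 gives the bound $\sum d(M_i)\le r-1$. It remains to prove that $a_n$ is comparable to $n^{d-1}$.

**Step 2: sums over windows.** Let $L_0\ge2$ be sufficiently large, and let $L_0\le L\le n$ be integers. Put
$$t_-=u(1-1/L),\qquad t_+=u/(1-1/L).$$
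Then $\kappa(t_\pm)$ is comparable to $1/L$, and $h(t_\pm)$ is comparable to $L^{-D}$. Also $(1-1/L)^i\ge1/4$ for $0\le i\le L$. Thus (10) and (11) give
$$L^{-D}\sum_{|i|\le L}a_{n+i}\le C\bigl(\varphi_n(t_-)+\varphi_n(t_+)+\exp(-n/L)\,L^{d-D}\bigr).$$

Take $\delta=1/n$. By (13), $[\varphi_n]_\delta\le Cn^{d-D}$. So for $0\le j\le D$, Lemma 4.4 gives
$$\varphi_n(t_\pm)\le C\bigl(n^{d-D}(n/L)^{j-1}+a_nL^{-j}\bigr).$$
The term
$$\exp(-n/L)L^{d-D}=n^{d-D}(n/L)^{D-d}\exp(-n/L)$$
is also at most $Cn^{d-D}(n/L)^{j-1}$. Taking $j=D$ and $j=D-1$, we find a constant $C_*$ such that, for all $L_0\le L\le n$,
$$\sum_{|i|\le L}a_{n+i}\le C_*\bigl(Ln^{d-1}+a_n\bigr),\tag{14}$$
$$\sum_{|i|\le L}a_{n+i}\le C_*\bigl(L^2n^{d-2}+La_n\bigr).\tag{15}$$

**Step 3: the upper bound.** Fix an integer $L\ge\max\{L_0,C_*^2\}$, and let $n\ge2L$. By (14), some $m$ with $|m-n|\le L$ satisfies
$$a_m\le C_*n^{d-1}+\frac{C_*}{2L}a_n.$$
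The window centered at $m$ contains $n$. Applying (14) at $m$ gives
$$a_n\le C_*(Lm^{d-1}+a_m)\le(2^{d-1}C_*L+C_*^2)\,n^{d-1}+\tfrac12a_n .$$
Hence $a_n=O(n^{d-1})$.

**Step 4: the lower bound.** We use the Hardy–Littlewood–Karamata theorem [Fe, XIII.5, Theorem 5]. It states that if $a_n\ge0$ and $\sum a_nx^n\sim\alpha(1-x)^{-d}$ as $x\uparrow1$, then $\sum_{i\le n}a_i\sim\alpha'n^d$, where $\alpha'=\alpha/d!$. By (12), it applies here.

Fix $0<\varepsilon<1$ and put $L=\lfloor\varepsilon n\rfloor$. The left side of (15) is asymptotic to
$$\alpha'\bigl((1+\varepsilon)^d-(1-\varepsilon)^d\bigr)n^d\ge2\alpha'\varepsilon n^d.$$
So for $n\gg0$,
$$\alpha'\varepsilon n^d\le C_*\varepsilon^2n^d+C_*\varepsilon na_n .$$
Choose $\varepsilon\le\alpha'/(2C_*)$. Then $a_n\ge\alpha'n^{d-1}/(2C_*)$ for $n\gg0$. Since every $a_n$ is positive, Theorem A follows. ∎

**Proof of Theorem B.** We may assume that $R$ is complete. Let $F$ be the minimal free resolution of a normalized dualizing complex, so that $\operatorname{rank}F_n=\mu^n(R)$. For $m\gg0$, the complex $F_{\ge m}[-m]$ is the minimal resolution of a finitely generated module. This module has infinite projective dimension because $R$ is not Gorenstein.

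Theorem A gives the stated bounds with some $\gamma\ge1$, and Proposition 3.3 excludes $\gamma=1$. The last assertion follows from $\beta_n(\omega_R)=\mu^{n+\dim R}(R)$. ∎

## 6. Proof of Theorem C

We build an exact minimal complex of period 4. We start with a complex that has the required ranks but is not exact. Then we enlarge the ring so that its homology cancels.

In this section tensor products are over $k$, and homological degrees lie in $\mathbb Z/4$. Since 4 is even, the usual sign rule and the Künneth formula apply. The dimension of a $\mathbb Z/4$-graded space is recorded as an element of $\Lambda=\mathbb Z[t]/(t^4-1)$. Rings and their modules sit in homological degree zero. A grading on a ring is called *internal*.

### Step 1: homology in the socle and homology in the top

Let $W$ be a graded space of dimension $w=2+2t+t^2+t^3$. Choose endomorphisms $\xi_1,\xi_2$ of $W$ of degree $-1$ with
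$$\ker\xi_1\cap\ker\xi_2=0,\qquad\operatorname{im}\xi_1+\operatorname{im}\xi_2=W.$$
To do this, use isomorphisms between components of equal dimension, the two projections $k^2\to k$, and the two inclusions $k\to k^2$.

Let $B=k[x_1,x_2]/(x_1,x_2)^2$, and write $(-)^\vee=\operatorname{Hom}_k(-,k)$. For a $B$-module $N$, the operator $x_1\otimes\xi_1+x_2\otimes\xi_2$ makes $N\otimes W$ a complex.

- For $N=B$, the differential is an injection $W\to\operatorname{Soc}(B)\otimes W$. The homology is its cokernel, of dimension $(2-t^{-1})w$.
- For $N=B^\vee$, the differential is a surjection $(B^\vee/\mathfrak m_BB^\vee)\otimes W\to W$. The homology is its kernel, of dimension $(2-t)w$.

Put $A=B^{\otimes7}$, $V=W^{\otimes7}$ and $v=w^7$. Give $A$ its standard internal grading. Let $\partial_A\in A_1\otimes\operatorname{End}(V)_{-1}$ be the tensor product differential. For an $A$-module $N$, write $\mathsf H(N)$ for the homology of $N\otimes V$.

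For $0\le j\le6$, put $N_j=B^{\otimes j}\otimes k^{\otimes(7-j)}$. The Künneth formula gives three facts.

(i) The map $\operatorname{Soc}(N_j)\otimes V\to\mathsf H(N_j)$ is surjective, and $\dim\mathsf H(N_j)=(2-t^{-1})^jv$.

(ii) The map $\mathsf H(N_j^\vee)\to(N_j^\vee/\mathfrak m_AN_j^\vee)\otimes V$ is injective, and $\dim\mathsf H(N_j^\vee)=(2-t)^jv$.

(iii) The homology $\mathsf H(A)$ lies in internal degree 7 and has dimension $(2-t^{-1})^7v$.

We have $v(1)=6^7$, $v(-1)=0$ and $v(\mathrm i)=(1+\mathrm i)^7=8-8\mathrm i$. Therefore
$$v=69988+69980\,t+69980\,t^2+69988\,t^3 .\tag{16}$$

**Lemma 6.1.** *As an additive monoid, $\Lambda v$ is generated by the elements $(2-t)^jv$ and $-t(2-t^{-1})^jv$ with $0\le j\le6$.*

*Proof.* The map $fv\mapsto(f(1),f(\mathrm i))$ embeds $\Lambda v$ as a lattice in $\mathbb R\times\mathbb C$. The listed elements map to $(1,z_j)$ and $-(1,\mathrm i\bar z_j)$, where $z_j=(2-\mathrm i)^j$.

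The points $z_0=1$, $z_1=2-\mathrm i$ and $z_6=-117-44\mathrm i$ form a nondegenerate triangle with vertices on both sides of the line $\operatorname{Re}z=\operatorname{Im}z$. The map $z\mapsto\mathrm i\bar z$ is reflection in this line. So the triangle and its reflection share an open set.

A real linear functional that is nonnegative on the listed elements restricts to an affine function on $\{1\}\times\mathbb C$. This function is nonnegative on the triangle and nonpositive on its reflection, so it is zero. Hence the listed elements generate $\mathbb R\times\mathbb C$ as a convex cone.

The negative of each listed element is therefore a nonnegative rational combination of listed elements. Clearing denominators shows that the monoid they generate is a group. This group is $\Lambda v$, because $1,(2-t),(2-t)^2,(2-t)^3$ span $\Lambda$ over $\mathbb Z$. ∎

### Step 2: making the differential generic

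Let $U$ be the dual space of $\operatorname{End}(V)_{-1}$, and let $\partial_U\in U\otimes\operatorname{End}(V)_{-1}$ be the canonical element. Put $\partial=\partial_A+\partial_U$.

Let $T$ be the quotient of $\operatorname{Sym}(A_1\oplus U)$ by the entries of $\partial^2$ and by all cubics. Setting $U=0$ gives a surjection $T\to A/A_{\ge3}$. Form the graded ring
$$S=T\times_{A/A_{\ge3}}A .$$
Thus $S_0=k$, $S_1=A_1\oplus U$, $S_2=T_2$, and $S_j=A_j$ for $j\ge3$.

We have $\partial^2=0$ over $S$, and the surjection $S\to A$ sends $\partial$ to $\partial_A$. So the definition of $\mathsf H(-)$ extends to $S$-modules. Put
$$\Sigma_S=\ker(S_2\to A_2)\oplus S_7 .$$
This subspace annihilates $S_{\ge1}$. It also annihilates every $N_j$ and $N_j^\vee$, because $j\le6$.

**Lemma 6.2.** *The map $\Sigma_S\otimes V\to\mathsf H(S)$ is surjective, and $\dim\mathsf H(S)\in\Lambda v$.*

*Proof.* We treat each internal degree. In degree 0 there is no homology, since $\partial_A$ is injective on $V$. In degrees $\ge3$, the homology agrees with that of $A\otimes V$. A cycle of degree 2 maps to a boundary in $A\otimes V$ by (iii). So it is homologous to an element of $\ker(S_2\to A_2)\otimes V$.

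For degree 1, let $y^{(n)}$ be the matrix of $\partial$ on $V_n$. The entries of the four matrices $y^{(n)}$, together with a basis of $A_1$, form five blocks of independent variables. The quadratic relations of $T$ are the entries of the products $y^{(n)}y^{(n+1)}$. They are homogeneous in each block.

Write $y=y^{(n)}$, and let $z$ be a column of linear forms with $yz=0$ in $T$. We must show that $z$ is a boundary. By homogeneity, we may assume that $z$ involves only one block.

- Suppose that the block is $y'=y^{(n+1)}$. Then in the polynomial ring
$$\sum_cy_{1c}z_c=\sum_{a,p}\lambda_{ap}\sum_cy_{ac}y'_{cp}$$
for scalars $\lambda_{ap}$. The coefficients of $y_{1c}$ give $z_c=\sum_py'_{cp}\lambda_{1p}$. So $z$ is a boundary.
- Suppose that the block is $y''=y^{(n-1)}$. Then
$$\sum_cy_{1c}z_c=\sum_{p,c}\lambda_{pc}\sum_ay''_{pa}y_{ac}.$$
The coefficients of $y_{2c}$ give $\lambda=0$. So $z=0$.
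- For any other block, $yz=0$ holds in the polynomial ring. The syzygies of a row of variables are generated by the Koszul relations. So each $z_c$ lies in the span of the entries of the first row of $y$, and also in that of the second row. Hence $z=0$.

This proves surjectivity, and shows that homology occurs only in internal degrees 2 and 7. The differential raises internal degree by one and lowers homological degree by one. Taking Euler characteristics, with weight $(-t)^j$ in internal degree $j$, gives
$$t^2\dim\mathsf H(S)^{(2)}-t^7\dim\mathsf H(S)^{(7)}=\sum_j(-t)^j(\dim_kS_j)\,v .$$
Here superscripts denote internal degree. By (iii), the degree 7 term lies in $\Lambda v$. Hence so does the degree 2 term. ∎

### Step 3: cancelling the homology

Apply Lemma 6.1 to $t\dim\mathsf H(S)$. We obtain a finite direct sum $N$ of modules $N_j$, and a finite direct sum $I$ of modules $N_j^\vee$, such that
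$$\dim\mathsf H(I)=t\,\dim\mathsf H(S\oplus N).$$

Put $\bar I=I/S_{\ge1}I$ and $\Sigma=\Sigma_S\oplus\operatorname{Soc}N$. By (ii), $\mathsf H(I)$ embeds in $\bar I\otimes V$. By (i) and Lemma 6.2, $\Sigma\otimes V$ surjects onto $\mathsf H(S\oplus N)$. So we can choose a $k$-linear map $\theta$ of degree $-1$ for which the composite
$$\mathsf H(I)\hookrightarrow\bar I\otimes V\xrightarrow{\ \theta\ }\Sigma\otimes V\twoheadrightarrow\mathsf H(S\oplus N)\tag{17}$$
is bijective.

Under the identification
$$\operatorname{Hom}(\bar I,\Sigma)\otimes\operatorname{End}(V)_{-1}=\operatorname{Hom}(U\otimes\bar I,\Sigma),$$
the map $\theta$ corresponds to a bilinear map $\nu\colon U\times\bar I\to\Sigma$. Explicitly, if $\partial_U=\sum u_a\otimes\zeta_a$, then $\theta=\sum\nu(u_a,-)\otimes\zeta_a$.

Start with the trivial extension $S\ltimes(N\oplus I)$. Its maximal ideal is $\mathfrak n=S_{\ge1}\oplus N\oplus I$. For $a\in\mathfrak n$, let $a_U$ be its component in $U$, and let $\bar a\in\bar I$ be the class of its component in $I$. Define a new product on $\mathfrak n$ by
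$$a*b=ab+\nu(a_U,\bar b)+\nu(b_U,\bar a).$$

This product is commutative. Both maps $a\mapsto a_U$ and $a\mapsto\bar a$ vanish on $\mathfrak n^2+\Sigma$, and $\Sigma\mathfrak n=0$ in the trivial extension. Hence
$$(a*b)*c=abc=a*(b*c).$$
So $*$ is associative and nilpotent. It makes $R=k\oplus\mathfrak n$ a finite-dimensional commutative local $k$-algebra, with $S$ as a subalgebra. Thus $(R\otimes V,\partial)$ is a minimal complex of free $R$-modules.

There is an exact sequence of $S$-modules
$$0\to S\oplus N\to R\to I\to0 .$$
For $s\in S_{\ge1}$ and $x\in I$, we have $s*x=sx+\nu(s_U,\bar x)$. So the connecting map $\mathsf H(I)\to\mathsf H(S\oplus N)$ is exactly the bijection (17). The long exact homology sequence gives $\mathsf H(R)=0$.

Unroll $R\otimes V$ to a $\mathbb Z$-graded exact complex of period 4. Its part in nonnegative degrees is the minimal free resolution of
$$M=\operatorname{coker}(R\otimes V_1\to R\otimes V_0).$$
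The Betti numbers of $M$ are given by (16). This proves Theorem C. ∎
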